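\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tP}{\widetilde P}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Marked length rigidity of Sinai billiards]{Marked length rigidity of Sinai billiards in every dimension}
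\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Remove finitely many disjoint convex bodies from a closed flat or hyperbolic manifold of dimension $n\ge 2$. Double the resulting billiard table along its boundary and record the least length in each free homotopy class. We show that this marked length spectrum determines the table up to isometry. This was known for planar Sinai tables with finite horizon. We also show that a Riemannian metric on the table which decreases none of these lengths cannot decrease the volume. As applications we obtain a H\"older stability estimate, and we prove that for $n\ge 3$ two finite horizon Sinai tables with $C^1$ conjugate billiard flows are isometric.
\end{abstract}
\maketitle

\section{Introduction}

The lengths of closed geodesics are among the simplest discrete data attached to a space, and it is natural to ask how much of the geometry they retain. Burns and Katok conjectured that a closed negatively curved manifold is determined by its marked length spectrum, that is, by the least length in each free homotopy class \cite{BK}. Otal \cite{O} and Croke \cite{C} proved this for surfaces. In higher dimension it is known for conformal metrics \cite{K}, when one metric is locally symmetric \cite{BCG,H}, and for nearby metrics \cite{GL}. A companion conjecture of Croke, Dairbekov and Sharafutdinov states that an inequality between the spectra implies the same inequality between the volumes \cite{CDS}. For surfaces it was proved in \cite{CD}.

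We answer both questions for dispersing billiards in every dimension. A \emph{table} $Q$ is obtained from a closed flat or hyperbolic $n$-manifold by removing finitely many disjoint convex bodies, the scatterers. The main example is a Sinai table, or periodic Lorentz gas, in a flat torus. Gluing two copies of $Q$ along the boundary gives its \emph{pillowcase} $DQ$. For a free homotopy class $c$ in $DQ$, let $L_Q(c)$ be the least length of a curve in $c$. We call $L_Q$ the marked length spectrum of $Q$. If $c$ contains a periodic billiard trajectory, then $L_Q(c)$ is its length. In other classes a shortest curve may glide along the scatterers.

Finamore and Leguil, who call $L_Q$ the enriched marked length spectrum, proved that it determines a Sinai table in the two-torus with finite horizon and $C^3$ boundary \cite{FiL}. They adapt Otal's argument, which rests on the crossing of geodesics in a surface. For planar open billiards see \cite{DKL,FlL}, and for flat cone surfaces see \cite{BL}. In higher dimension, Noakes and Stoyanov recover strictly convex obstacles in $\R^n$ from the travelling times of trajectories with known endpoints \cite{NS}. We know of no earlier theorem which recovers a Sinai table of dimension $n\ge3$ from the lengths of closed curves.

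Our main result is that two tables of any dimension $n\ge 2$ are isometric whenever a homeomorphism between them matches their marked length spectra (Corollary \ref{main}). The scatterers need not be smooth or strictly convex, the horizon may be infinite, and the tables are not assumed to be close to each other. More generally, if an arbitrary Riemannian metric on a table has spectrum at least $L_Q$, then its volume is at least that of $Q$, and equality forces an isometry (Theorem \ref{volume}). We deduce that for $n\ge3$ a finite horizon Sinai table is determined by the $C^1$ conjugacy class of its billiard flow (Theorem \ref{compare}), and we prove a stability estimate (Theorem \ref{stable}). Like \cite{FiL}, we use the lengths of gliding curves. We do not decide whether the periodic billiard trajectories alone suffice when $n\ge3$. Our markings come from homeomorphisms of the tables, whereas \cite{FiL} allows any diffeomorphism of the doubles.

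Our coding of homotopy classes follows the work of Bobok and Troubetzkoy on rational polygons \cite{BT}; see also \cite{DELS}. They identify homotopy classes in the pillowcase with symbolic codes, and use the codes to carry a family of parallel trajectories from one table to the other. We make the same identification in Theorem \ref{biject}. We then represent a family of parallel lines by the linear function whose gradient is tangent to it, and carry this function to the other table by means of the codes (Proposition \ref{transfer}). Averaging over all directions gives a map $F$ with Jacobian at most one. The averaging and the Jacobian estimate are due to Burago and Ivanov \cite{BI1,BI2,BI3}, and are related to the barycenter method of \cite{BCG}. The new point is that the transfer preserves inequalities between functions on each scatterer. This forces $F$ to send the boundary of each scatterer into the corresponding scatterer, so that $F$ compares the volumes of the tables themselves.

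\section{Homotopy classes and codes}

Throughout, $X$ is $\R^n$ or $\HH^n$ with $n\ge 2$, and $|xy|$ is the distance in $X$. A convex body is a compact convex set with nonempty interior.

\begin{definition}
Let $M=X/G$ be a closed oriented manifold, where $G$ is a discrete group of isometries acting freely. Let $(O_a)_{a\in A}$ be a nonempty, locally finite, $G$-invariant family of pairwise disjoint convex bodies in $X$. Put
$$\tQ=X\setminus\bigcup_{a\in A}\Int O_a,\qquad Q=\tQ/G .$$
We call $Q$ a \emph{table}. It is a \emph{Sinai table} if $M$ is a flat torus and each $\partial O_a$ is $C^3$ with positive definite second fundamental form.
\end{definition}

An isometry which preserves a convex body fixes its circumcenter. Hence $G$ acts freely on the alphabet $A$, and $A$ is infinite. The set $\tQ$ has Lipschitz boundary and connected interior, and it is simply connected if $n\ge 3$.

We also measure lengths with an arbitrary smooth Riemannian metric $g$ on $M$. We write $\rho_g$ for the resulting path distance in $\tQ$, and $L_{Q,g}$ for the marked length spectrum. The index $g$ is omitted for the given metric of constant curvature.

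A \emph{code} is a tuple $w=(a_1,\dots,a_k;\gamma)$ with $k\ge 2$ even, $a_i\in A$ and $\gamma\in G$, such that $a_{i+1}\ne a_i$ for all $i$. Here the sequence is extended by $a_{i+k}=\gamma a_i$. The length of $w$ is
$$\ell_{Q,g}(w)=\min\Big\{\sum_{i=1}^k\rho_g(q_i,q_{i+1})\colon\ q_i\in\partial O_{a_i},\ q_{k+1}=\gamma q_1\Big\}.$$
Take any points $q_i$ as in this formula and any paths in $\tQ$ from $q_i$ to $q_{i+1}$. Project the paths to $Q$ and place them alternately on the two sheets of $DQ$. The result is a closed curve, and we say that it and its free homotopy class have code $w$.

The following is the counterpart of the correspondence between codes and homotopy classes in \cite{BT}. Its proof glues copies of the table along walls, as in \cite{BFK}.

\begin{theorem}\label{biject}
Let $w$ be a code.
\begin{itemize}
\item[(i)] $\ell_{Q,g}(w)$ is the minimum of $L_{Q,g}(c)$ over the classes $c$ with code $w$.
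\item[(ii)] If $n\ge3$, then there is only one such class $c$ up to exchanging the sheets, and so $\ell_{Q,g}(w)=L_{Q,g}(c)$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) Minimizing points and paths give a curve with code $w$ and length $\ell_{Q,g}(w)$. We must show that a curve homotopic to one with code $w$ cannot be shorter.

Let $W$ be the group generated by $A$ with the relations $a^2=1$. Let $U$ be the quotient of $W\times\tQ$ by the identifications $(u,q)\sim(ua,q)$ for $q\in\partial O_a$. The copies of $\tQ$ are the vertices of a tree whose edges are the glued spheres, and each of these spheres separates $U$. Send $(u,q)$ to the projection of $q$ on the top or bottom sheet, according to the parity of $u$. This defines a covering $U\to DQ$.

After exchanging the sheets if necessary, a curve with code $w$ has a lift whose piece from $q_i$ to $q_{i+1}$ lies in the copy $a_1\cdots a_i$. The deck transformation
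$$\theta(u,q)=(a_1\cdots a_k\,\gamma(u),\gamma q)$$
shifts this lift by one period. Let $S_i$, $i\in\Z$, be the sphere containing the lift of $q_i$. Since $a_{i+1}\neq a_i$, these spheres form a line in the tree, and $\theta S_i=S_{i+k}$.

A freely homotopic curve has a lift $\eta\colon\R\to U$ with $\eta(t+1)=\theta\eta(t)$. Since $\eta([0,1])$ meets finitely many copies of $\tQ$, the curve $\eta$ runs from one end of the line to the other. So it meets every $S_i$. The first times $t_i$ at which it does so are increasing and satisfy $t_{i+k}=t_i+1$. The projections of the points $\eta(t_i)$ to $\tQ$ are admissible in the definition of $\ell_{Q,g}(w)$, which proves (i).

(ii) The spheres $\partial O_a$ are connected and $\tQ$ is simply connected. Hence any choice of the points $q_i$ and of the paths can be deformed to any other.
\end{proof}

\subsection{Application to billiards}

A periodic billiard trajectory has a code, obtained by listing the scatterers which a lift of it hits. If the period is odd, we run through it twice.

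\begin{proposition}
If the scatterers have $C^1$ boundary, then a periodic billiard trajectory with code $w$ has length $\ell_Q(w)$.
\end{proposition}

\begin{proof}
The function $\sum_{i=1}^k|x_ix_{i+1}|$, where $x_{k+1}=\gamma x_1$, is convex on $\prod_i O_{a_i}$. Its minimum is at most $\ell_Q(w)$. At the trajectory, its gradient in $x_i$ is the incoming velocity minus the outgoing one. This vector is normal to $\partial O_{a_i}$ and points into $O_{a_i}$, or vanishes. So the trajectory minimizes the function. Since it lies in $\tQ$, its length is also at least $\ell_Q(w)$.
\end{proof}

Let $P$ and $Q$ be tables of dimension $n$. A \emph{common labeling} is an isomorphism $G_P\to G_Q$ together with an equivariant bijection $A_P\to A_Q$. Given one, we write $G$ and $A$ for both tables, and $O^P_a$, $O^Q_a$ for corresponding scatterers. The two tables then have the same codes.

A homeomorphism $f\colon P\to Q$ extends over the scatterers by coning, and a lift of the extension defines a common labeling. It also induces a homeomorphism of the pillowcases, again called $f$, which preserves codes. Thus Theorem \ref{biject} has the following consequence.

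\begin{corollary}\label{homcode}
Let $f\colon P\to Q$ be a homeomorphism with $L_{P,g}(c)\ge L_Q(f(c))$ for all classes $c$. Then $\ell_{P,g}(w)\ge\ell_Q(w)$ for all codes $w$ of the induced labeling. The same holds with equalities in place of both inequalities.
\end{corollary}

\section{Horofunctions and centers}

Let $dv$ be the rotation invariant probability measure on $\Sph^{n-1}$. The \emph{horofunctions} on $\R^n$ are the functions $\beta_v+t$, where $t\in\R$ and
$$\beta_v(x)=\langle v,x\rangle,\qquad v\in\Sph^{n-1}.$$
For $\HH^n$ we use the hyperboloid model, with the form $\langle x,y\rangle=-x_0y_0+x_1y_1+\dots+x_ny_n$. The horofunctions are
$$\beta_\xi(x)=\log(-\langle x,\xi\rangle),\qquad \xi=t(1,v),\quad t>0,\quad v\in\Sph^{n-1}.$$
Here we put $\beta_v=\beta_{(1,v)}$, so that $\beta_\xi=\beta_v+\log t$. In both cases a horofunction is $1$-Lipschitz, and its gradient lines form a family of parallel (asymptotic) geodesics. We denote the space of horofunctions by $\cH\cong\Sph^{n-1}\times\R$.

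\begin{definition}
A \emph{virtual point} of $X$ is a locally bounded Borel function $p\colon\cH\to\R$ such that $p(\beta+t)=p(\beta)+t$. It \emph{lies in} a convex body $O$ if for all $\beta,\beta'\in\cH$
$$\beta\le\beta'\text{ on }O\quad\Longrightarrow\quad p(\beta)\le p(\beta').$$
\end{definition}

For example, a point $x\in O$ defines the virtual point $\beta\mapsto\beta(x)$, which lies in $O$. Isometries of $X$ act on virtual points by $(\gamma p)(\beta)=p(\beta\circ\gamma)$.

We define the \emph{center} $Z(p)\in X$ following \cite{BI2,BI3}. For $X=\R^n$ it is given by the formula for the Steiner point,
\begin{equation}\label{flat}
Z(p)=n\int p(\beta_v)\,v\,dv .
\end{equation}
For $X=\HH^n$, let $dm=t^{n-2}\,dt\,dv$ be the Lorentz invariant measure on the future light cone, and put
\begin{equation}\label{hyp}
Y(p)=\int_{\{p(\beta_\xi)\le0\}}\xi\,dm(\xi)=\frac1n\int (1,v)\,e^{-np(\beta_v)}\,dv .
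\end{equation}
This vector is timelike and future pointing, and $Z(p)$ is its multiple on the hyperboloid.

The center is equivariant under all isometries. In $\R^n$ this follows from the identity $n\int\langle v,y\rangle v\,dv=y$, and in $\HH^n$ from the first expression in \eqref{hyp}.

\begin{lemma}\label{inside}
If $p$ lies in a convex body $O$, then $Z(p)\in O$.
\end{lemma}

\begin{proof}
It suffices to show that $Z(p)$ belongs to each closed half-space containing $O$. By equivariance we may assume that the half-space is $\{x_n\le 0\}$. For $v\in\Sph^{n-1}$ with $v_n>0$, let $v^*$ be obtained from $v$ by changing the sign of $v_n$.

In $\R^n$ we have $\beta_v\le\beta_{v^*}$ on the half-space, so $p(\beta_v)\le p(\beta_{v^*})$. The last coordinate of $Z(p)$ is therefore
$$n\int_{\{v_n>0\}}\big(p(\beta_v)-p(\beta_{v^*})\big)\,v_n\,dv\le0 .$$
In $\HH^n$ we have $e^{\beta_v(x)}-e^{\beta_{v^*}(x)}=-2v_nx_n\ge0$ on the half-space, so $p(\beta_v)\ge p(\beta_{v^*})$. The last coordinate of $Y(p)$ is therefore
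\[\frac1n\int_{\{v_n>0\}}\big(e^{-np(\beta_v)}-e^{-np(\beta_{v^*})}\big)\,v_n\,dv\le0 .\qedhere\]
\end{proof}

The next lemma is the Jacobian estimate of Burago and Ivanov, in the form we need.

\begin{lemma}\label{jacobian}
Let $N$ be a connected Riemannian $n$-manifold with Lipschitz boundary, equipped with its path distance. Let $(p_q)_{q\in N}$ be virtual points such that $p_q(\beta)$ is Borel in $(q,\beta)$ and $1$-Lipschitz in $q$. Then $F(q)=Z(p_q)$ is locally Lipschitz, and almost everywhere the singular values of $DF$ satisfy
\begin{equation}\label{trace}
s_1+\dots+s_n\le n .
\end{equation}
In particular $|\det DF|\le1$, with equality only where $DF$ is an isometry.
\end{lemma}

\begin{proof}
The Lipschitz property follows from \eqref{flat} and \eqref{hyp}. By the theorems of Rademacher and Fubini, for almost every $q$ the function $q'\mapsto p_{q'}(\beta)$ is differentiable at $q$ for almost every $\beta$. Fix such a $q$. In the hyperbolic case, apply an isometry so that $F(q)=(1,0)$.

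Let $\omega_v$ be the gradient at $q$ of $q'\mapsto p_{q'}(\beta_v)$, so that $|\omega_v|\le1$. Differentiation under the integral sign gives
$$DF(q)e=\pm\, n\int\langle\omega_v,e\rangle\, v\,d\nu(v).$$
In $\R^n$ the sign is $+$ and $d\nu=dv$. In $\HH^n$ the sign is $-$, and $\nu$ is the probability measure proportional to $e^{-np_q(\beta_v)}dv$. Choose orthonormal bases with $DF(q)e_j=s_jf_j$. By the Cauchy--Schwarz inequality,
$$\sum_j s_j=\pm\, n\int\sum_j\langle\omega_v,e_j\rangle\langle v,f_j\rangle\,d\nu(v)\le n .$$
The last assertion is the inequality between the arithmetic and geometric means.
\end{proof}

To treat the cases of equality and near equality we recall two forms of Reshetnyak's rigidity theorem.

\begin{theorem}\label{reshetnyak}\cite{KMS}
Let $F$ be a locally Lipschitz map between smooth oriented Riemannian $n$-manifolds. If $DF$ is an orientation preserving isometry almost everywhere, then $F$ is a smooth local isometry.
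\end{theorem}

\begin{theorem}\label{fjm}\cite{FJM}
For every bounded connected Lipschitz domain $\Omega\subset\R^n$ there is a constant $C$ with the following property. For each $F\in W^{1,2}(\Omega,\R^n)$ there is $R\in SO(n)$ such that
$$\int_\Omega|DF-R|^2\le C\int_\Omega\dist(DF,SO(n))^2 .$$
\end{theorem}

\section{Transfer of parallel families, the map $F$}\label{sec:F}

In this section we work under the following hypothesis, and $X$ denotes the model space of $Q$.

\begin{assumption}\label{assume}
The tables $P$ and $Q$ have a common labeling, $g$ is a Riemannian metric on $M_P$, and $\ell_{P,g}(w)\ge\ell_Q(w)$ for every code $w$.
\end{assumption}

\begin{definition}
A \emph{chain} is a sequence $\bq=(q_1,\dots,q_k)$, $k\ge1$, of points $q_i\in\partial O^P_{a_i}$, with arbitrary letters $a_i$. A sequence $\bx=(x_1,\dots,x_k)$ in $X$ is \emph{related} to $\bq$ if $x_i\in O^Q_{a_i}$ for all $i$. Their lengths are
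$$|\bq|=\sum_{i=1}^{k-1}\rho_g(q_i,q_{i+1}),\qquad |\bx|=\sum_{i=1}^{k-1}|x_ix_{i+1}| .$$
\end{definition}

Note that $|\bq|$ is measured inside $\tP$, while the segments of $\bx$ may pass through scatterers. We first pass from periodic codes to arbitrary chains.

\begin{lemma}\label{closing}
There is a constant $C_0$ such that every chain $\bq$ has a related sequence $\bx$ with $|\bx|\le|\bq|+C_0$.
\end{lemma}

\begin{proof}
If $a_{i+1}=a_i$, we can delete $q_{i+1}$, which does not increase $|\bq|$, and afterwards put $x_{i+1}=x_i$. So we may assume that consecutive letters differ.

Since $P$ is compact and $A$ is infinite, there is $r$ such that every point of $\tP$ is within $\rho_g$-distance $r$ of every $G$-orbit and of at least four scatterers. Choose $\gamma\in G$ with $\rho_g(q_k,\gamma q_1)\le r$. Append to $a_1,\dots,a_k$ one or two distinct letters, so that the total number of letters is even. Take them different from $a_k$ and $\gamma a_1$, and such that their scatterers are within $r$ of $q_k$. Together with $\gamma$ this gives a code $w$, and
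$$\ell_Q(w)\le\ell_{P,g}(w)\le|\bq|+5r .$$
Let $\bx$ consist of the first $k$ points of a minimizer for $\ell_Q(w)$. The distance in $X$ is at most the path distance in $\tQ$, so $|\bx|\le\ell_Q(w)$.
\end{proof}

For $\beta\in\cH$, a chain $\bq$ and a point $q\in\tP$, put
$$E(\beta,\bq,q)=|\bq|+\rho_g(q_k,q)+\max_{\bx}\big(\beta(x_k)-|\bx|\big),$$
where the maximum is over the sequences related to $\bq$. The \emph{transfer} of $\beta$ is the function
$$\beta^\sharp(q)=\inf_{\bq}E(\beta,\bq,q),\qquad q\in\tP .$$
The infimum is modeled on McShane's formula for extending Lipschitz functions.

\begin{proposition}\label{transfer}
The transfer has the following properties.
\begin{itemize}
\item[(i)] If $\beta\le\beta'$ on $O^Q_a$, then $\beta^\sharp\le(\beta')^\sharp$ on $\partial O^P_a$.
\item[(ii)] $\beta^\sharp$ is finite and $1$-Lipschitz for $\rho_g$.
\item[(iii)] The function $(q,\beta)\mapsto\beta^\sharp(q)$ is locally bounded and upper semicontinuous.
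\item[(iv)] $(\beta+t)^\sharp=\beta^\sharp+t$ for $t\in\R$, and $(\beta\circ\gamma)^\sharp=\beta^\sharp\circ\gamma$ for $\gamma\in G$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Let $q\in\partial O^P_a$, let $\bq$ be a chain, and let $\bq^+$ be obtained by appending $q$ to $\bq$. A sequence related to $\bq^+$ consists of a sequence $\bx$ related to $\bq$, followed by a point $y\in O^Q_a$. Since $\beta'$ is $1$-Lipschitz,
$$\beta(y)-|x_ky|\le\beta'(y)-|x_ky|\le\beta'(x_k).$$
As $|\bq^+|=|\bq|+\rho_g(q_k,q)$, it follows that
\begin{equation}\label{append}
E(\beta,\bq^+,q)\le E(\beta',\bq,q).
\end{equation}
Taking the infimum over $\bq$ proves (i).

(ii) Let again $q\in\partial O^P_a$. Apply \eqref{append} with $\beta'=\beta$, and then Lemma \ref{closing} to $\bq^+$. This gives the first of the inequalities
\begin{equation}\label{bounds}
\min_{O^Q_a}\beta-C_0\le\beta^\sharp(q)\le\max_{O^Q_a}\beta .
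\end{equation}
The second comes from the chain consisting of $q$ alone. Thus $\beta^\sharp$ is an infimum of $1$-Lipschitz functions which is finite at some point, and (ii) follows.

(iii) Local boundedness follows from \eqref{bounds} and (ii). For a fixed chain, $E(\beta,\bq,q)$ is continuous in $(q,\beta)$, so the infimum is upper semicontinuous.

(iv) The first identity is immediate. The second holds because $G$ permutes chains and related sequences and preserves their lengths.
\end{proof}

\noindent{\bf The map $F$.}
By Proposition \ref{transfer}, each $q\in\tP$ defines a virtual point $p_q(\beta)=\beta^\sharp(q)$. We put
$$F\colon\tP\to X,\qquad F(q)=Z(p_q).$$

\begin{proposition}\label{mapF}
The map $F$ is $G$-equivariant and locally Lipschitz. It satisfies \eqref{trace} almost everywhere with respect to $g$, and
$$F(\partial O^P_a)\subset O^Q_a\qquad\text{for every }a\in A .$$
\end{proposition}

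\begin{proof}
Proposition \ref{transfer}(iv) gives $p_{\gamma q}=\gamma p_q$, so $F$ is equivariant. Lemma \ref{jacobian} applies by (ii) and (iii). If $q\in\partial O_a^P$, then (i) says that $p_q$ lies in $O_a^Q$. Hence $F(q)\in O_a^Q$ by Lemma \ref{inside}.
\end{proof}

We also write $F$ for the induced map $P\to M_Q$. Let $J=\det DF$, and let $P_0=F^{-1}(\Int Q)$. By Proposition \ref{mapF}, $P_0$ is contained in $\Int P$.

\begin{lemma}\label{degree}
We have $F(P_0)=\Int Q$ and, for one of the two orientations of $M_P$,
\begin{equation}\label{area}
\int_{P_0}J\,d\!\vol_g=\vol(Q).
\end{equation}
\end{lemma}

\begin{proof}
Choose interior points $o_a\in O_a^P$ and $o_a'\in O_a^Q$ equivariantly. For $q\in\partial O^P_a$, map the segment from $o_a$ to $q$ proportionally onto the segment from $o'_a$ to $F(q)$. By convexity this extension sends $O^P_a$ into $O^Q_a$.

We obtain a continuous map $M_P\to M_Q$ which induces an isomorphism of fundamental groups. Both manifolds are aspherical, so it is a homotopy equivalence, and it has degree one for a suitable orientation. The preimage of $\Int Q$ under this map is exactly $P_0$, where the map is locally Lipschitz. Both claims now follow from the degree formula.
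\end{proof}

\section{The Results}

\begin{theorem}\label{volume}
Let $P,Q$ be tables of dimension $n\ge2$ with a common labeling, and let $g$ be a Riemannian metric on $M_P$. If $\ell_{P,g}(w)\ge\ell_Q(w)$ for every code $w$, then
$$\vol_g(P)\ge\vol(Q).$$
If equality holds, then $(\Int P,g)$ is isometric to $\Int Q$ by a map which respects the labeling.
\end{theorem}

\begin{proof}
By Proposition \ref{mapF} we have $|J|\le1$ almost everywhere. So \eqref{area} gives
$$\vol(Q)=\int_{P_0}J\,d\!\vol_g\le\vol_g(P_0)\le\vol_g(P).$$

Suppose that equality holds. Then $P_0$ has full measure in $P$, and $J=1$ almost everywhere. By Lemma \ref{jacobian}, $DF$ is an orientation preserving isometry almost everywhere. Theorem \ref{reshetnyak} shows that $F$ is a local isometry on $\Int P$.

Since $P_0$ is dense, $F(P)\subset Q$. Since $F$ is open on $\Int P$, we get $P_0=\Int P$. Thus $F$ maps $\Int P$ onto $\Int Q$. If some point had two preimages, so would all nearby points, and $\vol_g(P)$ would exceed $\vol(Q)$. Hence $F$ is an isometry. It respects the labeling by Proposition \ref{mapF}.
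\end{proof}

By Corollary \ref{homcode}, the theorem applies whenever a homeomorphism $f\colon P\to Q$ satisfies $L_{P,g}\ge L_Q\circ f$.

We next relate the spectrum to the billiard flow. Let $Q$ be a Sinai table with \emph{finite horizon}, which means that every line meets the interior of a scatterer. Let $V_Q$ be the set of unit vectors based on $\partial Q$ which point into $Q$ or are tangent to $\partial Q$. Its boundary $\partial V_Q$ is the unit tangent bundle of $\partial Q$. Let $T_Q\colon V_Q\to V_Q$ be the billiard map, with tangential collisions counted. Let $\tau_Q$ be the length of the flight, and let $\lambda_Q=\langle v,dq\rangle$ be the canonical $1$-form on $V_Q$. We recall three standard facts \cite{SC,BCST}.
\begin{itemize}
\item[(a)] The billiard flow $\phi_t$ is continuous on its phase space, which is $Q\times\Sph^{n-1}$ with incoming and reflected vectors identified.
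\item[(b)] If $T_Qu\notin\partial V_Q$, then $T_Q$ is differentiable near $u$, and $T_Q^*\lambda_Q-\lambda_Q=d\tau_Q$ there.
\item[(c)] For almost every $u$ the orbit avoids $\partial V_Q$, and the tangent space at $u$ is spanned by vectors which tend to zero under forward or under backward iteration.
\end{itemize}

\begin{definition}
Let $P,Q$ be tables of dimension $n$. We write
\begin{itemize}
\item $P\equiv_{\rm len}Q$ if $L_P=L_Q\circ f$ for some homeomorphism $f\colon P\to Q$;
\item $P\equiv_{\rm code}Q$ if $\ell_P=\ell_Q$ for some common labeling;
\item $P\equiv_{\rm iso}Q$ if some isometry $M_P\to M_Q$ maps $P$ onto $Q$.
\end{itemize}
For Sinai tables with finite horizon we write $P\equiv_{\rm flow}Q$ if their flows are $C^1$ conjugate. By this we mean that there are a $C^1$ diffeomorphism $h\colon V_P\to V_Q$ and a $C^1$ function $\sigma$ on $V_P$ such that
\begin{equation}\label{conj}
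h\circ T_P=T_Q\circ h,\qquad \tau_Q\circ h=\tau_P+\sigma\circ T_P-\sigma .
\end{equation}
\end{definition}

\begin{proposition}\label{flow}
Let $P,Q$ be Sinai tables with finite horizon and $n\ge3$. If $P\equiv_{\rm flow}Q$, then $P\equiv_{\rm code}Q$.
\end{proposition}

\begin{proof}
{\bf I.} We construct the labeling. By \eqref{conj}, the formula
$$\Phi(\phi_tu)=\phi_{t-\sigma(u)}(hu),\qquad u\in V_P,$$
defines a bijection of the phase spaces which commutes with the flows. For large $t_0$ the map $(u,t)\mapsto\phi_tu$ is a continuous surjection from the compact set $V_P\times[0,t_0]$ onto the phase space. Hence $\Phi$ is a homeomorphism.

The phase space of $\tP$ is obtained from $\tP\times\Sph^{n-1}$ by folding each boundary component onto a disc bundle over $\partial O^P_a$. These spaces are all simply connected, since $n\ge3$. By van Kampen's theorem so is the phase space of $\tP$, and likewise that of $\tQ$. Thus $\Phi$ lifts to a homeomorphism $\widetilde\Phi$ between them, equivariant under an isomorphism $G_P\to G_Q$. Then $\widetilde h(u)=\phi_{\sigma(u)}\widetilde\Phi(u)$ is an equivariant lift of $h$ which conjugates the lifted billiard maps. The components of its domain and of its range correspond to the scatterers, so $\widetilde h$ defines a common labeling.

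{\bf II.} We show that $h$ preserves gliding. By (b) and \eqref{conj}, the continuous $1$-form $h^*\lambda_Q-\lambda_P-d\sigma$ is invariant along every orbit which avoids $\partial V_P$. It is bounded, so it vanishes by (c). Therefore
\begin{equation}\label{exact}
h^*\lambda_Q=\lambda_P+d\sigma ,
\end{equation}
and $h^*d\lambda_Q=d\lambda_P$ by Stokes' theorem.

On $\partial V_P$ the kernel of $d\lambda_P$ is spanned by the generator of the geodesic flow of $\partial P$, and similarly for $Q$. So $h$ maps orbits of one geodesic flow to orbits of the other. It also preserves their direction. Indeed, $h$ preserves the orientation $(d\lambda)^{n-1}$, hence the boundary orientation $\lambda\wedge(d\lambda)^{n-2}$. This means that $h^*\lambda_Q$ is positive on the generator.

The length of a geodesic arc is the integral of $\lambda$ along the corresponding orbit. By \eqref{exact}, an arc of length $s$ from $u$ to $u'$ is therefore mapped to an arc of length $s+\sigma(u')-\sigma(u)$. By \eqref{conj}, the same formula holds for a flight from $u$ to $u'=T_Pu$.

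{\bf III.} Let $w$ be a code, and take points $q_i$ and shortest paths which realize $\ell_P(w)$. Shortest paths in $\tP$ are $C^1$ \cite{AA}. They are straight in the interior, and a straight segment which leaves a scatterer cannot return to it. So each path consists of finitely many flights and geodesic arcs of the boundary, joined tangentially. At $q_i$, the first variation along $\partial O^P_{a_i}$ shows that the incoming and outgoing velocities have the same tangential component. Hence they are related by reflection.

Thus the whole curve is a concatenation of flights $u\mapsto T_Pu$ and of orbit arcs of the geodesic flow in $\partial V_P$, each starting at the point of $V_P$ where the previous one ends. Applying $\widetilde h$ gives a path in $\tQ$ which visits the scatterers of $w$ in order and closes up under the group element of $w$. By {\bf II} its length is $\ell_P(w)$, since the terms with $\sigma$ cancel. Hence $\ell_Q(w)\le\ell_P(w)$. Using $h^{-1}$ we get equality.
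\end{proof}

\begin{theorem}\label{compare}
For tables $P,Q$ of dimension $n\ge2$ the following are equivalent.
\begin{enumerate}
\item $P\equiv_{\rm len}Q$.
\item $P\equiv_{\rm code}Q$.
\item $\vol(P)\le\vol(Q)$, and $\ell_P\ge\ell_Q$ for some common labeling.
\item $P\equiv_{\rm iso}Q$.
\end{enumerate}
For Sinai tables with finite horizon and $n\ge3$, they are also equivalent to
\begin{enumerate}
\item[(5)] $P\equiv_{\rm flow}Q$.
\end{enumerate}
\end{theorem}

\begin{proof}
An isometry gives (1) and (5). Corollary \ref{homcode} shows that (1) implies (2), and Proposition \ref{flow} shows that (5) implies (2). Theorem \ref{volume}, with $P$ and $Q$ exchanged, shows that (2) implies (3).

If (3) holds, we are in the equality case of Theorem \ref{volume}. Then $F$ is a local isometry on the connected open set $\Int\tP$. So the two model spaces coincide, and $F$ is the restriction of an isometry of $X$. This isometry is equivariant, and the induced isometry $M_P\to M_Q$ maps $P$ onto $Q$.
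\end{proof}

\begin{corollary}\label{main}
In every dimension $n\ge2$, a table is determined up to isometry by its marked length spectrum. In particular, the marked length spectrum of a Sinai table determines the flat torus and the shapes and positions of the scatterers, up to a common isometry.
\end{corollary}

The map $F$ also controls tables whose spectra nearly agree.

\begin{theorem}\label{stable}
Let $P$ be a table in a flat torus and let $A_0\subset A$ be finite. There are $C,\eps_0>0$ with the following property. Suppose that a table $Q$ in a flat torus has a common labeling with $P$ for which
$$e^{-\eps}\le\ell_Q(w)/\ell_P(w)\le e^{\eps}\qquad\text{for all codes }w,$$
where $0<\eps\le\eps_0$. Then, after an isometry of $\R^n$, the Hausdorff distance between $O^P_a$ and $O^Q_a$ is at most $C\eps^{1/(n+2)}$ for all $a\in A_0$.
\end{theorem}

If $A_0$ contains a letter and its translates by generators of the lattice, the estimate controls the lattice as well.

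\begin{proof}
The constants $c,C$ below depend only on $P$ and $A_0$. Theorem \ref{volume}, applied to $Q$ with all lengths multiplied by $e^\eps$, gives $\vol(Q)\ge e^{-n\eps}\vol(P)$. Multiplying instead the lengths in $P$ by $e^\eps$, we obtain a map $F$ as in Section \ref{sec:F}. In the flat metrics its singular values have sum at most $ne^\eps$, so $|J|\le e^{n\eps}$. After reflecting $Q$ if necessary, \eqref{area} gives
\begin{equation}\label{small}
\vol(P\setminus P_0)\le C\eps,\qquad \int_P(1-e^{-n\eps}J)\le C\eps .
\end{equation}

A matrix $B$ whose singular values have sum at most $n$ satisfies
$$\dist(B,SO(n))^2\le C(1-\det B).$$
Near $SO(n)$ this follows from $\log s\le (s-1)-c(s-1)^2$, and elsewhere from compactness. Hence $\int_P\dist(DF,SO(n))^2\le C\eps$.

Fix a bounded connected Lipschitz domain $\Omega\subset\tP$ which contains all points of $\Int\tP$ within distance $1$ of the scatterers labeled by $A_0$. By Theorem \ref{fjm} and the Poincar\'e inequality, after a rigid motion of $Q$ we have $\int_\Omega|F(q)-q|^2\le C\eps$. Since $F$ is uniformly Lipschitz and $\Omega$ satisfies an interior cone condition,
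$$|F(q)-q|\le\delta:=C\eps^{1/(n+2)}\qquad\text{on }\overline\Omega .$$

Let $a\in A_0$. Since $F(\partial O_a^P)\subset O_a^Q$, convexity shows that $O^P_a$ lies in the $\delta$-neighborhood of $O^Q_a$. Comparing support functions, we see that for small $\eps_0$ the body $O^Q_a$ contains a fixed ball $B_0\subset\Int O_a^P$.

Fix $t_0<1/2$ smaller than half the least distance between scatterers of $P$. Suppose that $y\in O^Q_a$ has distance $t\in(0,t_0]$ from $O^P_a$. The convex hull of $y$ and $B_0$ contains a ball of radius $ct$ lying within $t/2$ of $y$. This ball is contained in $O_a^Q\cap\Omega$. If $ct>2\delta$, then $F$ maps the concentric ball of half the radius into $O^Q_a$, and \eqref{small} gives $t^n\le C\eps$. So in every case $t\le C\delta$. For small $\eps_0$ this excludes $t=t_0$. As $O_a^Q$ is connected, it lies in the $C\delta$-neighborhood of $O^P_a$.
\end{proof}

\begin{remark}
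The proof of Theorem \ref{volume} also covers bounded tables with corners, such as polygons and polyhedra. Let $P$ and $Q$ be closures of bounded connected Lipschitz domains in $X$. Suppose that $\partial Q$ is covered by finitely many convex bodies $O_a$ which meet $Q$ and whose interiors are disjoint from $Q$. Let $f\colon P\to Q$ be a homeomorphism, and put $\Gamma_a=f^{-1}(O_a)$. Assume that for every finite word $a_1\dots a_k$, a shortest closed path in $(P,g)$ visiting the sets $\Gamma_{a_i}$ in order is at least as long as a shortest closed path in $Q$ visiting the sets $O_{a_i}$ in order. Then $\vol_g(P)\ge\vol(Q)$, and equality implies that the interiors are isometric.

To see this, take $G$ trivial, and let a chain consist of letters $a_i$ together with points $q_i\in\Gamma_{a_i}$. Lemma \ref{closing} holds because every chain closes up at bounded cost. Propositions \ref{transfer} and \ref{mapF} hold with $\Gamma_a$ in place of $\partial O^P_a$. The geodesic homotopy from $F$ to $f$ keeps the image of $\Gamma_a$ in $O_a$. Hence $F$ has degree $\pm1$ over $\Int Q$, which gives Lemma \ref{degree}.
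\end{remark}

\begin{example}
Convexity cannot be dropped from Corollary \ref{main}. Hollow out a chamber inside one scatterer, and connect it to the table by a tunnel which is much longer than it is wide. A curve which enters the chamber runs through the tunnel twice. It can be shortened within its homotopy class in the pillowcase by turning back inside the tunnel, changing sheet at the tunnel wall if necessary. So no shortest curve reaches the chamber, and we can change the shape and the volume of the chamber without changing the marked length spectrum.
\end{example}

\end{document}
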